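\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\HH{\mathcal H}
\newcommand\MM{\mathcal M}
\newcommand\NN{\mathcal N}
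\newcommand\g{\mathfrak g}
\newcommand\kk{\mathfrak k}
\newcommand\nn{\mathfrak n}
\newcommand\ff{\mathbf f}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Quantum homogeneous spaces of subexponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected semisimple compact Lie group and $q>0$, $q\ne1$. We find, up to Morita equivalence and inclusions of finite index, all ergodic actions of $G_q$ whose multiplicities grow subexponentially. They come from explicit Fock spaces attached to a Levi subalgebra, an involution of its semisimple part, an irreducible unitary representation of the fixed point subalgebra, and a noncommutative torus. Nothing is assumed about the rank, the fusion rules or the existence of an embedding into $C(G_q)$.

We also prove that the von Neumann algebra of such an action is a finite direct sum of amplified noncommutative tori, with no summand of type III or II$_1$.
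\end{abstract}

\maketitle

\section*{Introduction}

Ergodic actions on unital C$^*$-algebras are the noncommutative counterparts of homogeneous spaces. For a compact group the multiplicity of an irreducible representation in such an algebra is at most its dimension~\cite{HLS}, and for $SU(2)$ all ergodic actions were found by Wassermann~\cite{Wa}. For the $q$-deformations $G_q$ the multiplicity bound can fail, and exponential growth occurs~\cite{BDV}. In rank one the picture is nevertheless complete. After Tomatsu's work on coideals~\cite{To}, De Commer and Yamashita~\cite{DY2} described the ergodic actions of $SU_q(2)$ by weighted graphs. These form a very large family, in which the actions of classical size correspond to a short list of extended Dynkin diagrams.

In higher rank many actions of classical size have been constructed. Among them are the quotients by quantum subgroups, Letzter's quantum symmetric spaces~\cite{Le}, and algebras obtained from deformations of quantized enveloping algebras~\cite{DC,DCN,DCM}. Recently Bhattacharjee, Giselsson and Neshveyev~\cite{BGN} showed, using a conjectural asymptotic property of highest weight vectors in tensor products, that the Cuntz--Pimsner algebra of a Cartan subproduct system $(V_{n\lambda})_{n\ge0}$ is ergodic, and they identified it with a quotient by a quantum subgroup. The semiclassical theory suggests what the general action should look like. By Drinfeld~\cite{Dr} and Karolinsky~\cite{Ka}, a Poisson homogeneous space of $G$ is governed by a Levi subalgebra, a real form of its semisimple part and a Lagrangian subspace of its center. The classification results known to us for a fixed $q\ne1$ concern special classes of actions. The closest are those of Neshveyev and Yamashita~\cite{NY} on dimension-preserving fiber functors and of Hoshino~\cite{Ho} on module categories with the fusion rules of a maximal torus in type~A.

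Here we treat all ergodic actions of $G_q$ with subexponentially growing multiplicities. This class contains every coideal of $C(G_q)$ and every equivariant quantization of a homogeneous matrix bundle that preserves multiplicities. We show that such an action is implemented on a Fock space by operators satisfying
$$
e_ie_j^*-q^{-(\alpha_i,\alpha_j)}e_j^*e_i=\delta_{ij}-c_{ij}K_iK_j,
$$
where the $c_{ij}$ are central elements of a noncommutative torus. The matrix $c$ encodes a subset $S$ of the simple roots, an involution $\theta$ of the corresponding semisimple Lie algebra $\g_S$, and a weight $\nu$ of $\g_S^\theta$. The Fock space has a positive scalar product exactly when $\nu$ is regular, dominant and integral (Theorem~\ref{thm:positive}). Its locally finite operators then form an ergodic action. Our main result, Theorem~\ref{thm:main}, says that every ergodic action of subexponential growth has finite index in an action Morita equivalent to one of these models. Thus, up to abelian and finite modifications, the only stabilizers that survive quantization are symmetric subgroups of Levi subgroups. Theorem~\ref{thm:vN} describes the von Neumann algebras, extending what is known for $C(G_q)$ from Soibelman's work~\cite{So}.

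\smallskip

Section~\ref{sec:prelim} fixes conventions and contains the only use of the growth assumption. Sums over Weyl group orbits act on the Grothendieck group of equivariant modules by integer matrices of bounded norm. As in Kronecker's theorem on algebraic integers, integrality makes this bound very restrictive: the matrices are sparse.

The models are constructed in Section~\ref{sec:models}. The idea of producing quantum homogeneous spaces from relations of this kind is due to De Commer~\cite{DC}, and it was developed in~\cite{DCN,DCM}. Similar relations occur in the work of Enomoto and Kashiwara~\cite{EK}. In type A without a diagram involution, positivity was studied by De Commer and Moore~\cite{DCMo}. We prove the general positivity criterion in the appendix.

In Section~\ref{sec:main} we start from an abstract action and probe it with the modules $V_\lambda$ for large $\lambda$, using asymptotics of the type proposed in~\cite{BGN}. Sparseness produces minimal projections in the centralizer of the invariant state, restricted to the weight zero part. These give the operators $e_i$, and a second application of sparseness bounds the index. We do not list the finite index subalgebras of the models, and we do not decide when two models are Morita equivalent.

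\bigskip

\section{Quantum groups and ergodic actions}\label{sec:prelim}

\subsection{Conventions for \texorpdfstring{$q$}{q}-deformations}
Let $G$ be a simply connected semisimple compact Lie group with complexified Lie algebra $\g$, maximal torus $T$, Weyl group $W$, positive roots $\Delta_+$, simple roots $\alpha_1,\dots,\alpha_r$, weight lattice $P$ and dominant weights $P_+$. Let $\rho$ be half the sum of the positive roots. Since $G_q\cong G_{q^{-1}}$, we assume that $0<q<1$. We write $\N=\{1,2,\dots\}$.

Our conventions for $U=U_q\g$ are those of~\cite{NT,BGN}, but we use the generators $X_i=(q_i^{-1}-q_i)^{1/2}E_i$. The element $K_i$ acts on vectors of weight $\mu$ by $q^{(\alpha_i,\mu)}$. The elements $X_i$ have weights $\alpha_i$, satisfy the quantum Serre relations, and
\begin{equation}\label{eq:U}
X_iX_j^*-q^{-(\alpha_i,\alpha_j)}X_j^*X_i=\delta_{ij}(1-K_i^2),\qquad
\hat\Delta(X_i)=X_i\otimes1+K_i\otimes X_i .
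\end{equation}
All $U$-modules are unions of finite dimensional ones with weights in $P$. We denote by $V_\lambda$ the simple unitary module with highest weight $\lambda$, and by $\xi_\lambda$ a unit highest weight vector. The notation $\lambda\to\infty$ means that $(\lambda,\alpha_i)\to\infty$ for every $i$.

Formal exponentials are written $z^\mu$. Let $\chi_\lambda\in R(G)=\Z[P]^W$ be the character of $V_\lambda$, and put
$$
m_\lambda=\sum_{\mu\in W\lambda}z^\mu,\qquad D=\prod_{\alpha\in\Delta_+}(1-z^{-\alpha})=\sum_{w\in W}(-1)^wz^{w\rho-\rho}.
$$

We will use gradings by the group $\Lambda=P\oplus\R\supset P$. An element $\gamma=(\mu,t)$ has \emph{weight} $\mu$ and \emph{height} $\hgt\gamma=2(\mu,\rho)+t$, and we write $(\alpha,\gamma)$ for $(\alpha,\mu)$. A grading of a $U$-module is required to refine the weight decomposition and to give $X_i$ and $X_i^*$ the degrees $\alpha_i$ and $-\alpha_i$. The modules $V_\lambda$ are graded by $P$. Comparison with Verma modules gives, for $s>0$,
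\begin{equation}\label{eq:Z}
\sum_\mu\dim V_\lambda(\mu)\,q^{-s\hgt\mu}\le Z_s\,q^{-s\hgt\lambda},\qquad Z_s=\prod_{\alpha\in\Delta_+}(1-q^{s\hgt\alpha})^{-1}.
\end{equation}

\subsection{Ergodic actions and equivariant modules}\label{ssec:erg}
The regular elements of a unital C$^*$-algebra $A$ with a right action of $G_q$ form a $U$-module $*$-algebra $\A$. In particular,
\begin{equation}\label{eq:leibniz}
X_i(ab)=X_i(a)b+K_i(a)X_i(b),\qquad X_i(a)^*=-X_i^*(K_i^{-1}(a^*)).
\end{equation}
The following fact holds in any module $*$-algebra.
\begin{itemize}
\item[(F)] If $(y_k)_k$ is an orthonormal basis of a finite dimensional submodule, for an invariant scalar product, then $\sum_ky_ky_k^*$ is invariant.
\end{itemize}
We say that a unital equivariant inclusion $A\subset B$ has \emph{finite index} if the regular subalgebra of $B$ is finitely generated as a right $\A$-module.

Assume that the action on $A$ is ergodic, and let $\phi$ be the invariant state. It is faithful, as $G_q$ is coamenable. By~\cite{Bo,BDV}, the multiplicity $\mult_\lambda$ of $V_\lambda$ in $\A$ is finite, $\phi$ extends to a faithful normal state on $M=\pi_\phi(A)''$, and the modular group preserves the isotypical components of $\A$. The representation of $U$ on $\A\subset L^2(M,\phi)$ is a $*$-representation.

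Let $\sigma$ be the automorphism of $\A$ with $\phi(ab)=\phi(b\sigma(a))$. It is diagonalizable with positive eigenvalues and preserves weights. Applying $\phi(X_i(a)b)=-\phi(K_i(a)X_i(b))$ twice gives $\sigma X_i=q^{-(\alpha_i,\alpha_i)}X_i\sigma$. We therefore get a grading of $\A$ by declaring that $a$ has degree $\gamma$ if it has the weight of $\gamma$ and $\sigma(a)=q^{-\hgt\gamma}a$.

The torus $T$ and the modular group generate a compact abelian group of automorphisms of~$M$. Its spectral subspaces $M_\gamma$, $\gamma\in\Lambda$, are the $\sigma$-weak closures of the spaces $\A_\gamma$. The state $\phi$ is tracial on $M_0$, and
\begin{equation}\label{eq:KMS}
\phi(aa^*)=q^{-\hgt\gamma}\phi(a^*a)\quad\text{for}\quad a\in M_\gamma.
\end{equation}

We need a graded version $\MM$ of the module category of $A$ from~\cite{DY1}. Its objects are the direct summands of the right $\A$-modules $V\otimes\A$, where $V$ is a graded finite dimensional unitary $U$-module. Its morphisms are the $\A$-linear intertwiners of degree zero. Thus a morphism $V\otimes\A\to V'\otimes\A$ is an element of $\B(V,V')\otimes\A$, determined by an intertwiner $V\to V'\otimes\A$. The category $\MM$ is a C$^*$-category with finite dimensional morphism spaces, so it is semisimple.

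Let $I$ be the set of isomorphism classes of simple objects, and $o\in I$ the class of $\A$. The functors $V_\lambda\otimes-$ make $\Z[I]$ an $R(G)$-module. By Frobenius reciprocity, $f\in R(G)$ and its complex conjugate $\bar f$ act by adjoint operators on $\C[I]\subset\ell^2(I)$. The formula
$$
d(b)=\sum_kq^{-\hgt\deg\xi_k}\phi(b_{kk}),\qquad b\in\End_\MM(V\otimes\A),
$$
where $(\xi_k)_k$ is a homogeneous orthonormal basis of $V$, defines a faithful trace on $\MM$. For $y\in I$ we write $d(y)$ for the trace of the identity morphism.

\subsection{Subexponential growth}

\begin{definition}
An ergodic action has \emph{subexponential growth} if for every $\eps>0$ the numbers $\mult_\lambda\exp(-\eps\hgt\lambda)$, $\lambda\in P_+$, are bounded.
\end{definition}

\begin{proposition}\label{prop:norm}
For an ergodic action of subexponential growth, every $f\in R(G)$ acts on $\ell^2(I)$ with norm at most $\|f\|_\infty=\max_T|f|$. In particular,
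\begin{equation}\label{eq:sparse}
\|m_\lambda\|\le|W|\quad\text{and}\quad\|m_\lambda\delta_o\|_{\ell^1}\le|W|^2\quad\text{for all}\quad\lambda\in P_+.
\end{equation}
Moreover, $\mult_\lambda\le\dim V_\lambda$.
\end{proposition}

\bp
For fixed $V$ and $V'$, the dimension of $\Hom_U(V,V_\lambda\otimes V'\otimes\A)$ grows subexponentially in~$\lambda$. Hence so does $(\chi_\lambda\xi,\xi)$ for any unit vector $\xi\in\C[I]$. The element $(\bar ff)^n$ is a combination of the characters $\chi_\lambda$ with $\hgt\lambda\le Cn$. By orthonormality of characters, its coefficients are bounded by $\|f\|_\infty^{2n}$. For $n$ a power of two, the Cauchy--Schwarz inequality now gives
$$
\|f\xi\|^{2n}\le((\bar ff)^n\xi,\xi)\le\|f\|_\infty^{2n}\exp(o(n)).
$$
This proves the first claim. The second inequality in~\eqref{eq:sparse} follows from the first, since $m_\lambda\delta_o$ has integer coordinates. The same argument applies to the category defined without gradings. There $\mult_\lambda$ is a diagonal matrix coefficient of $\bar\chi_\lambda$, which gives the last claim.
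\ep

\bigskip

\section{A family of models: twisted Fock spaces}\label{sec:models}

\subsection{Fock spaces and symmetric pairs}\label{ssec:fock}
Take a subset $S\subset\{1,\dots,r\}$, an involution $\tau$ of $S$ preserving the products $(\alpha_i,\alpha_j)$, and nonzero real numbers $c_i=c_{\tau i}$ ($i\in S$) that are positive when $\tau i\ne i$. Put $c_{ij}=c_i$ if $i\in S$ and $j=\tau i$, and $c_{ij}=0$ otherwise. Let $\Gamma_0\subset P$ be generated by the elements $\alpha_i-\alpha_{\tau i}$, and put $\bar P=P/\Gamma_0$. The height is well defined on $\bar P$.

On a $\bar P$-graded space with a Hermitian form, consider operators $e_i$ of degree $\alpha_i$ ($1\le i\le r$) such that
\begin{equation}\label{eq:rel}
(e_ie_j^*-q^{-(\alpha_i,\alpha_j)}e_j^*e_i)h=\delta_{ij}h-q^{(\alpha_i+\alpha_j,\gamma)}hc_{ij}\qquad(\deg h=\gamma).
\end{equation}
A vector is \emph{singular} if it is killed by all $e_i$. There is a unique such space $L(c)$ that has a nondegenerate form and is generated by a singular vector $v$ of degree zero with $(v,v)=1$; it is constructed in Section~\ref{ssec:verma}. For example, $V_\lambda$ is, up to a shift of degrees, the space $L(c)$ with $c_{ij}=\delta_{ij}q^{2(\lambda,\alpha_i)}$.

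By~\eqref{eq:U}, if the $e_i$ satisfy~\eqref{eq:rel} on $L$ and $V$ is a unitary $U$-module, then so do the operators
\begin{equation}\label{eq:tensor}
X_i\otimes1+K_i\otimes e_i\quad\text{on}\quad V\otimes L.
\end{equation}

Put $\bar\alpha_i=(\alpha_i+\alpha_{\tau i})/2$ for $i\in S$, and let $\mathfrak a$ be the real span of these vectors. We identify the lattice they generate with the subgroup $\bar Q_S\subset\bar P$ generated by the $\alpha_i$, $i\in S$. Define signs $\eps_i$ and a vector $\nu\in\mathfrak a$ by
$$
c_i=\eps_i\,q^{2(\nu,\bar\alpha_i)-(\bar\alpha_i,\bar\alpha_i)}.
$$
Let $\g_S\subset\g$ be generated by the Chevalley generators $E_i,F_i$ with $i\in S$, and let $\theta$ be its involution $E_i\mapsto\eps_iE_{\tau i}$, $F_i\mapsto\eps_iF_{\tau i}$. Every involution of $\g_S$ is conjugate to one of this form. The Lie algebra $\kk=\g_S^\theta$ is reductive. The fixed part of the Cartan subalgebra of $\g_S$ contains a regular element, so it is a Cartan subalgebra of $\kk$. Denote by $\Delta^\theta_+\subset\bar Q_S$ the positive roots of $\kk$ and by $W_\theta$ its Weyl group.

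\begin{theorem}\label{thm:positive}
The form on $L(c)$ is positive definite if and only if $(\nu,\beta^\vee)\in\N$ for all $\beta\in\Delta_+^\theta$. In this case
$$
\ch L(c)=D^{-1}\sum_{w\in W_\theta}(-1)^wz^{w\nu-\nu}.
$$
\end{theorem}

The proof occupies Appendix~\ref{app}. The condition says that $\nu$, minus half the sum of $\Delta^\theta_+$, is the highest weight of a finite dimensional irreducible unitary $\kk$-module, which we denote by $Y_\nu$.

\subsection{Fock modules over noncommutative tori}

\begin{definition}\label{def:datum}
A \emph{datum} $(\NN,c)$ consists of a twisted group $*$-algebra $\NN=\bigoplus_{\gamma\in\Gamma}\NN_\gamma$ of a subgroup $\Gamma\subset\Lambda$ of elements of height zero, and a self-adjoint $r\times r$ matrix $c$ of central elements of $\NN$. We require that whenever $c_{ij}\ne0$, it has degree $\alpha_i-\alpha_j$ and $(\alpha_i+\alpha_j,\Gamma)=0$.
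\end{definition}

The weight map identifies $\Gamma$ with a subgroup of $P$. If $c_{ij}$ and $c_{kl}$ are nonzero, then $(\alpha_i\pm\alpha_j,\alpha_k\mp\alpha_l)=0$, so $(\alpha_i,\alpha_k)=(\alpha_j,\alpha_l)$. For $k=i$ this forces $l=j$. Hence the support of $c$ is the graph of an involution $\tau$ of a set $S$ as above, and $\Gamma_0\subset\Gamma\perp\mathfrak a$.

Put $c_i=c_{ii}\in\R$ if $\tau i=i$, and $c_i=\|c_{i,\tau i}\|$ otherwise. These numbers determine $\theta$ and $\nu$. We call the datum \emph{admissible} if $(\nu,\beta^\vee)\in\N$ for all $\beta\in\Delta^\theta_+$. Admissible data thus arise from an arbitrary triple $(S,\theta,Y_\nu)$, a lattice $\Gamma_0\subset\Gamma\perp\mathfrak a$, and a twisted group algebra of $\Gamma$ in which the elements with degrees in $\Gamma_0$ are central.

A \emph{Fock module} over a datum is a $\Lambda$-graded unitary right $\NN$-module $\HH=\bigoplus_\gamma\HH_\gamma$ with $\NN$-linear operators $e_i$ of degree $\alpha_i$ satisfying~\eqref{eq:rel}. We require that the $\HH_\gamma$ are mutually orthogonal finite dimensional Hilbert spaces, and that the character
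$$
\ch\HH=\sum_{\gamma\in\Lambda/\Gamma}\dim\HH_\gamma\,z^\gamma
$$
has only finitely many terms above any given height. Formula~\eqref{eq:tensor} defines Fock modules $V\otimes\HH$. Graded finite dimensional unitary $U$-modules are Fock modules over $(\C,(\delta_{ij}))$.

For $\gamma\in\Lambda/\Gamma$ put $c_i^\gamma=q^{2(\bar\alpha_i,\gamma)}c_i$. These numbers have the same $\theta$, and their parameter is $\nu+\bar\gamma$, where $\bar\gamma$ is the orthogonal projection of the weight of $\gamma$ to $\mathfrak a$.

\begin{lemma}\label{lem:fock}
Every Fock module $\HH$ is an orthogonal direct sum of simple modules $F_\gamma$, where $F_\gamma$ is generated by a singular vector of degree $\gamma\in\Lambda/\Gamma$. The module $F_\gamma$ exists if and only if $L(c^\gamma)$ is positive definite, and then $\ch F_\gamma=z^\gamma\ch L(c^\gamma)$. In this case the multiplicity of $F_\gamma$ in $\HH$, which is the dimension of the space of singular vectors in $\HH_\gamma$, equals the coefficient of $z^\gamma$ in $D\ch\HH$.
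\end{lemma}

\bp
For $i\in S$ with $i>\tau i$, write $c_{i,\tau i}=c_iu_i$ and compose $e_i$ with multiplication by the central unitary $u_i^*$. The resulting operators satisfy the scalar relations of Section~\ref{ssec:fock}. Under them a unit singular vector $v$ of degree $\gamma$ generates a copy of $L(c^\gamma)$, and orthogonal singular vectors generate orthogonal copies. So the Fock module generated by $v$ is $L(c^\gamma)\otimes\NN$. Conversely, this formula defines $F_\gamma$ when $L(c^\gamma)$ is positive definite. Its singular vectors form the space $v\NN$.

The orthogonal complement of the submodule generated by all singular vectors is zero, since otherwise it would contain a vector of maximal height. This gives the decomposition. By Theorem~\ref{thm:positive}, the terms of $D\ch F_\gamma$ other than $z^\gamma$ have degrees with parameters $w(\nu+\bar\gamma)$, $w\ne1$. These are not dominant, and the last claim follows.
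\ep

The module $V\otimes F_\gamma$ is generated by $V\otimes v$, so it has length at most $\dim V$.

\subsection{The associated actions}
Let $\HH$ be a Fock module of finite length. On the $*$-algebra spanned by the homogeneous $\NN$-linear operators on $\HH$, let $K_i$ act according to the weights, and put
\begin{equation}\label{eq:inner}
X_i(a)=e_ia-K_i(a)e_i,\qquad X_i^*(a)=e_i^*a-K_i(a)e_i^*.
\end{equation}
For arbitrary operators $e_i$ of degree $\alpha_i$ these formulas imply~\eqref{eq:leibniz}, as well as
\begin{equation}\label{eq:t}
(X_iX_j^*-q^{-(\alpha_i,\alpha_j)}X_j^*X_i)(a)=\delta_{ij}(1-K_i^2)(a)-\big(t_{ij}a-K_iK_j(a)t_{ij}\big),
\end{equation}
where $t_{ij}=\delta_{ij}-e_ie_j^*+q^{-(\alpha_i,\alpha_j)}e_j^*e_i$. On a Fock module the last bracket vanishes by~\eqref{eq:rel}.

Let $\A(\HH)$ be the $*$-algebra of operators that generate finite dimensional spaces under $K_i$, $X_i$ and $X_i^*$. On finite dimensional weight modules the Serre relations follow from the other relations, by the representation theory of $U_{q_i}\mathfrak{sl}_2$. So $\A(\HH)$ is a graded $U$-module $*$-algebra. Comparing~\eqref{eq:tensor} and~\eqref{eq:inner}, we get the following.
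\begin{itemize}
\item[(A)] A weight-preserving map $\xi\mapsto a_\xi$ from $V$ to the above operators is $U$-equivariant if and only if $\xi\otimes h\mapsto a_\xi h$ intertwines the operators $e_i$, $e_i^*$ on $V\otimes\HH$ and $\HH$.
\end{itemize}

\begin{proposition}\label{prop:model}
The algebra $\A(\HH)$ is the regular subalgebra of a $G_q$-C$^*$-algebra $A(\HH)$, in which $V_\lambda$ has multiplicity at most $(\operatorname{length}\HH)^2\dim V_\lambda$. If $\HH$ is simple, the action is ergodic.
\end{proposition}

\bp
A weight-preserving intertwiner $F_\gamma\to F_{\gamma'}$ maps the generator to a singular vector of prescribed weight. So such intertwiners form a space of dimension at most one, consisting of multiples of a unitary. By (A) this gives the multiplicity bound. It also shows that the invariant elements form a finite dimensional C$^*$-algebra of bounded operators, equal to $\C$ if $\HH$ is simple.

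By (F), every element of $\A(\HH)$ is bounded on $\HH$ and has a finite universal C$^*$-norm. The coaction extends to the enveloping C$^*$-algebra $A(\HH)$. As the isotypical components are finite dimensional, completion adds no regular elements.
\ep

For an admissible datum we write $A(\NN,c)$ for the ergodic action $A(F_0)$.

\begin{remark}
By (A) and Lemma~\ref{lem:fock}, the multiplicity of $V_\lambda$ in $A(\NN,c)$ is
$$
\sum_{w\in W_\theta}(-1)^w\sum_{\mu\in\nu-w\nu+\Gamma}\dim V_\lambda(\mu).
$$
Let $H\subset G$ be generated by the connected subgroup corresponding to $\kk$ and the annihilator of $\Gamma$ in $T$. By Weyl's character formula for $\kk$, the sum equals $\dim\Hom_H(V_\lambda,\B(Y_\nu))$, computed at $q=1$. So $A(\NN,c)$ has the multiplicities of the matrix bundle with fiber $\B(Y_\nu)$ over $H\backslash G$. For $\theta=\mathrm{id}$ the groups $H$ are the Poisson--Lie subgroups of $G$, which include the stabilizers appearing in~\cite{BGN}. For $S=\{1,\dots,r\}$ we get symmetric spaces.
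\end{remark}

\bigskip

\section{Ergodic actions of subexponential growth}\label{sec:main}

Until Section~\ref{ssec:class} we fix an ergodic action on $A$ of subexponential growth and use the notation of Section~\ref{ssec:erg}.

\subsection{Asymptotics of singular vectors}
For finite dimensional $U$-modules the next lemma amounts to the regular case of the conjecture in~\cite{BGN}, which is verified there for $SU(N)$.

\begin{lemma}\label{lem:asym}
Let $\HH$ be a Fock module and $\gamma\in\Lambda$. For large $\lambda$, taking the coefficient of $\xi_\lambda$ is a bijection from the singular vectors in $(V_\lambda\otimes\HH)_{\lambda+\gamma}$ onto $\HH_\gamma$. The vector corresponding to $h$ is $\xi_\lambda\otimes h+o(1)$ as $\lambda\to\infty$.
\end{lemma}

\bp
As $c\to0$, any fixed finite set of homogeneous components of $L(c)$, together with the form and the operators $e_i$, converges to the corresponding part of $L(0)$. The space $L(0)$ is positive definite and has character $D^{-1}$, see Section~\ref{ssec:verma}. This applies to $V_\lambda$ as $\lambda\to\infty$.

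Only finitely many spaces $V_\lambda(\lambda-\beta)\otimes\HH_{\gamma+\beta}$ contribute to the degree $\lambda+\gamma$. On those with $\beta\ne0$, the operator $\sum_iX_i^*X_i\otimes1$ is bounded below uniformly in large $\lambda$, because $L(0)$ has no singular vectors of nonzero degree. A singular vector $\eta$ satisfies
$$
\|(X_i\otimes1)\eta\|=\|(K_i\otimes e_i)\eta\|\le Cq^{(\lambda,\alpha_i)}\|\eta\|.
$$
So the part of $\eta$ orthogonal to $\xi_\lambda\otimes\HH_\gamma$ has norm $o(1)\|\eta\|$. It remains to compare dimensions.

The summands $F_{\lambda+\gamma'}$ of $V_\lambda\otimes\HH$ with $\hgt\gamma'\ge\hgt\gamma$ have $\gamma'$ in a finite set independent of $\lambda$, and $c^{\lambda+\gamma'}\to0$. Let $s_{\gamma'}$ be their multiplicities. For large $\lambda$ we get
$$
z^\lambda D^{-1}\ch\HH=D^{-1}\sum_{\gamma'}s_{\gamma'}z^{\lambda+\gamma'}
$$
in all degrees of height at least $\hgt(\lambda+\gamma)$. Hence $s_\gamma=\dim\HH_\gamma$.
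\ep

\begin{lemma}\label{lem:lift}
Let $E=V\otimes\A$, and let $a\in\B(V)\otimes\A$ have degree zero. For large $\lambda$ there are uniformly bounded elements
$$
a_\lambda\in\End_\MM(V_\lambda\otimes E)\subset\B(V_\lambda)\otimes\B(V)\otimes\A
$$
with $\|a_\lambda(\xi_\lambda\otimes1)-\xi_\lambda\otimes a\|\to0$. They are self-adjoint if $a$ is.
\end{lemma}

\bp
Equip $\B(V)\otimes\A=\End_\A(E)$ with the adjoint action of $U$. Choose a self-adjoint graded finite dimensional submodule $Y$ containing $a$, with an invariant scalar product. The morphisms lying in $\B(V_\lambda)\otimes Y$ correspond to the degree zero intertwiners $V_\lambda\to V_\lambda\otimes Y$. Let $a_\lambda$ correspond to the intertwiner that sends $\xi_\lambda$ to the singular vector $\xi_\lambda\otimes a+o(1)$. The norm of this intertwiner is the norm of that vector, so $a_\lambda$ is uniformly bounded. If $a=a^*$, then $a_\lambda^*=a_\lambda$ by the injectivity in Lemma~\ref{lem:asym}.
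\ep

\subsection{Minimal projections}\label{ssec:min}

\begin{proposition}\label{prop:atomic}
The von Neumann algebra $M_0$ is atomic.
\end{proposition}

\bp
The element $m_\mu$ is a combination of characters $\chi_{\mu'}$ with $\mu'\le\mu$. Hence, by~\eqref{eq:Z}, every $y$ in the support of $m_\mu\delta_o$ satisfies $d(y)\le Z_1q^{-\hgt\mu}$. Since $\chi_\lambda=\sum_{\mu\in P_+}\dim V_\lambda(\mu)m_\mu$, we obtain from~\eqref{eq:sparse} and~\eqref{eq:Z} that
$$
\sum_{y\in I}(\chi_\lambda\delta_o)(y)\,d(y)^{1/2}\le Cq^{-\hgt\lambda/2},\qquad C=|W|^2Z_1^{1/2}Z_{1/2}.
$$
Let $\tr$ be the normalization of $d$ on $\End_\MM(V_\lambda\otimes\A)$. We have $d(V_\lambda\otimes\A)\ge q^{-\hgt\lambda}$. Splitting projections into minimal ones, we conclude that
\begin{equation}\label{eq:half}
\sum_k\tr(r_k)^{1/2}\le C
\end{equation}
for all mutually orthogonal projections $r_k$ in this algebra.

For $b\in\End_\MM(V_\lambda\otimes\A)$, the operator $(\iota\otimes\phi)(b)$ is an endomorphism of $V_\lambda$, so it is the scalar $\tr(b)$. Evaluating it on $\xi_\lambda$ and using Lemma~\ref{lem:lift}, we get $\tr(a_\lambda^n)\to\phi(a^n)$ for every self-adjoint $a\in\A_0$. So the distribution of $a_\lambda$ converges weakly to that of $a$.

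Let $p_1,\dots,p_n\in M_0$ be mutually orthogonal projections. By Kaplansky's density theorem, the distribution of $\sum_kkp_k$ is a weak limit of distributions of elements $a_\lambda$. Applying~\eqref{eq:half} to their spectral projections for the intervals $(k-\frac12,k+\frac12)$ gives $\sum_k\phi(p_k)^{1/2}\le C$. A diffuse summand of trace $t>0$ could be cut into $n$ equal parts, giving $\sqrt{nt}\le C$ for all $n$.
\ep

Let $p\in M_0$ be a minimal projection. Each nonzero space $pM_\gamma p$ is spanned by a unitary of $pMp$, and then $\hgt\gamma=0$ by~\eqref{eq:KMS}. Thus $\NN=\bigoplus_\gamma pM_\gamma p$ is a twisted group algebra of a group $\Gamma$ as in Definition~\ref{def:datum}, and $pMp$ is its von Neumann algebra. Put
$$
\HH=\bigoplus_{\gamma\in\Lambda}M_\gamma p\subset L^2(M,\phi).
$$
This is a graded unitary right $\NN$-module. Choose a set of representatives $\gamma$ of $\Lambda/\Gamma$, and in each $M_\gamma p$ a maximal family of partial isometries with source $p$ and orthogonal ranges. The ranges of all these partial isometries are mutually orthogonal, so~\eqref{eq:KMS} gives
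$$
\sum_{\gamma\in\Lambda/\Gamma}q^{-\hgt\gamma}\dim\HH_\gamma\le\phi(p)^{-1}.
$$
Hence $\HH$ satisfies the finiteness conditions required of a Fock module. The ranges add up to the central support $\hat p$ of $p$ in $M$, so
\begin{equation}\label{eq:corner}
M\hat p\cong\B(H)\mathbin{\bar\otimes}pMp
\end{equation}
for a Hilbert space $H$ of dimension $\sum_{\gamma\in\Lambda/\Gamma}\dim\HH_\gamma$.

Replacing $p$ by the range of one of these partial isometries of maximal height, we may and will assume that $\HH_\gamma=0$ whenever $\hgt\gamma>0$. Density and finite dimensionality give $\HH=\A p$.

\subsection{Commutation relations}
The proof of the next lemma uses the chain rule for closable derivations, in the way familiar from the theory of noncommutative Dirichlet forms~\cite{CS}.

\begin{lemma}\label{lem:local}
If $a\in\A$ and $ap=0$, then $X_i(a)p=0$ for all $i$.
\end{lemma}

\bp
We may assume that $a$ is homogeneous and $\|a\|\le1$. Write $X=X_i$, $K_i(a)=\kappa a$, $b=a^*a$ and $a_n=a(1-b)^n$. Then $\|a_n\|\to0$. Since $bp=0$ and $X((1-b)^n)p\in\HH_{\alpha_i}=0$, we have $X(a_n)p=X(a)p$. It is therefore enough to show that $X(a_n)\to0$ weakly in $L^2(M,\phi)$. For $y\in\A$ we have $(X(a_n),y)=(a_n,X^*(y))\to0$, so we only need a bound on $\|X(a_n)\|_2$.

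As $b$ lies in the centralizer of $\phi$, left and right multiplication by $b$ are commuting positive contractions $L$ and $R$ on $L^2(M,\phi)$. Put $g_n=\sum_{k=0}^{n-1}(1-L)^k(1-R)^{n-1-k}$. Then $Lg_n$ and $Rg_n$ are contractions, hence so is $(LR)^{1/2}g_n$. Let $a=ub^{1/2}$ be the polar decomposition in $M$. From $X(b)=X(a^*)a+\kappa^{-1}a^*X(a)$ we get
$$
X(a_n)=(1-R)^nX(a)-\kappa\,u\cdot(LR)^{1/2}g_n\big(X(a^*)u\big)-u\cdot Lg_n\big(u^*X(a)\big).
$$
All three terms are bounded in $L^2(M,\phi)$ uniformly in $n$.
\ep

\begin{proposition}\label{prop:inner}
There are an admissible datum $(\NN,c)$ and operators $e_i$ making $\HH$ a Fock module over it, such that~\eqref{eq:inner} holds on $\HH$ for all $a\in\A$. The representation of $\A$ on $\HH$ is faithful.
\end{proposition}

\bp
By Lemma~\ref{lem:local} we can define $e_i(ap)=X_i(a)p$. The first identity in~\eqref{eq:leibniz} gives the first formula in~\eqref{eq:inner}, and taking adjoints gives the second. The operator $e_i$ is the only operator of degree $\alpha_i$ satisfying the first formula, since any such operator kills $p$. Conjugating by right multiplication with a homogeneous unitary of $\NN$, we conclude that $e_i$ is $\NN$-linear.

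By~\eqref{eq:U} and~\eqref{eq:t}, we have $t_{ij}a=K_iK_j(a)t_{ij}$ for $a\in\A$. Since the spaces $\HH_\gamma$ are finite dimensional, this extends by density to all $a\in M_\gamma$. Taking $a=p$ shows that $c_{ij}=t_{ij}(p)$ belongs to $\NN$. Taking $a=h\in\HH_\gamma$ gives
$$
t_{ij}(h)=q^{(\alpha_i+\alpha_j,\gamma)}hc_{ij},
$$
which is~\eqref{eq:rel}. For a unitary $u\in\NN_\gamma$, $\NN$-linearity yields $c_{ij}u=q^{(\alpha_i+\alpha_j,\gamma)}uc_{ij}$. If $c_{ij}\ne0$, comparing norms shows that $(\alpha_i+\alpha_j,\gamma)=0$, and then $c_{ij}$ is central. Finally, $t_{ij}^*=t_{ji}$ gives $c_{ij}^*=c_{ji}$.

So $(\NN,c)$ is a datum. Since $p$ is a singular vector of degree zero, the datum is admissible by Lemma~\ref{lem:fock} and Theorem~\ref{thm:positive}. The kernel of the representation of $\A$ is a proper $U$-invariant ideal. By (F) and ergodicity it is zero.
\ep

\subsection{A Bessel inequality}\label{ssec:bessel}
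We do not yet know that $\HH$ has finite length. To prove this we consider all equivariant modules at once. By~\eqref{eq:inner}, a morphism $V\otimes\A\to V'\otimes\A$ in $\MM$ acts as a morphism of Fock modules $V\otimes\HH\to V'\otimes\HH$. So $\Phi(E)=E\otimes_\A\HH$ defines a functor from $\MM$ to Fock modules, with $\Phi(V\otimes E)=V\otimes\Phi(E)$.

The central supports of two minimal projections of $M_0$ are equal or orthogonal. By Proposition~\ref{prop:atomic} we can choose projections $p_k$ as in Section~\ref{ssec:min} with $\sum_k\hat p_k=1$. We get groups $\Gamma_k$ and functors $\Phi_k$. Let $J$ be the disjoint union of the sets $\Lambda/\Gamma_k$. For $\gamma\in\Lambda/\Gamma_k\subset J$, write $\Phi(E)_\gamma$ for $\Phi_k(E)_\gamma$, and let $s(E,\gamma)$ be the dimension of the space of singular vectors in it.

\begin{proposition}\label{prop:bessel}
The matrix $(s(y,\gamma))_{y\in I,\gamma\in J}$ defines an operator $\ell^2(I)\to\ell^2(J)$ of norm at most $|W|$. In particular, each of its rows and columns has sum at most $|W|^2$.
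\end{proposition}

\bp
Fix $\xi\in\C[I]$ and a finite set $F\subset J$. Choose $E_0=V_0'\otimes\A$ containing all objects in the support of $\xi$, and put $E=V_\rho\otimes V_\rho\otimes E_0=V\otimes\A$. The degree zero part of $\B(V)\otimes M$ contains the operators $hh'^*$ with $h,h'\in\Phi(E)_\gamma$, so it maps onto $\bigoplus_{\gamma\in F}\B(\Phi(E)_\gamma)$. By density, so does the degree zero part of $\B(V)\otimes\A$.

Let $\Sigma_\gamma$ be the space of singular vectors in $\Phi(V_\lambda\otimes E)_{\lambda+\gamma}$. Lemma~\ref{lem:asym} identifies it with $\Phi(E)_\gamma$, and under this identification the morphisms $a_\lambda$ of Lemma~\ref{lem:lift} converge to $a$. Hence, for large $\lambda$, the algebra $\End_\MM(V_\lambda\otimes E)$ maps onto $\bigoplus_{\gamma\in F}\B(\Sigma_\gamma)$. So the nonzero spaces $\Sigma_\gamma$ are pairwise nonisomorphic simple modules over it. The simple module $\Hom_\MM(y,V_\lambda\otimes E)$ occurs in $\Sigma_\gamma$ with multiplicity $s(y,\lambda+\gamma)$. Therefore the matrix
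\begin{equation}\label{eq:partial}
(s(y,\lambda+\gamma))_{y\subset V_\lambda\otimes E,\ \gamma\in F}
\end{equation}
has all row and column sums at most one, and it is a contraction.

For large $\lambda$, Weyl's character formula gives $m_\lambda=\sum_w(-1)^w\chi_{\lambda+w\rho-\rho}$, and all the modules $V_{\lambda+w\rho-\rho}$ occur in $V_\lambda\otimes V_\rho\otimes V_\rho$. Thus $m_\lambda\xi$ is supported on summands of $V_\lambda\otimes E$. Extend $s$ and $\dim\Phi(\cdot)_\gamma$ linearly to $\C[I]$. By Lemma~\ref{lem:asym}, for large $\lambda$ and $\gamma\in F$,
$$
s(m_\lambda\xi,\lambda+\gamma)=\sum_w(-1)^w\dim\Phi(\xi)_{\gamma+\rho-w\rho}.
$$
This is the coefficient of $z^\gamma$ in $D\ch\Phi(\xi)$. By Lemma~\ref{lem:fock} it equals $s(\xi,\gamma)$ if $F_\gamma$ exists, while otherwise $s(\xi,\gamma)=0$. Since~\eqref{eq:partial} is a contraction, \eqref{eq:sparse} gives
$$
\sum_{\gamma\in F}|s(\xi,\gamma)|^2\le\|m_\lambda\xi\|^2\le|W|^2\|\xi\|^2.
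$$
The last claim holds because the entries are nonnegative integers.
\ep

\subsection{Classification}\label{ssec:class}

\begin{theorem}\label{thm:main}
Let $G$ be a simply connected semisimple compact Lie group and $0<q<1$. For an ergodic action of $G_q$ on a unital C$^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
\item[(1)] the action has subexponential growth;
\item[(2)] $\mult_\lambda\le\dim V_\lambda$ for all $\lambda\in P_+$;
\item[(3)] there are an admissible datum $(\NN,c)$ and a Fock module $\HH$ over it, of length at most $|W|^2$, such that $A(\HH)$ is equivariantly Morita equivalent to $A(\NN,c)$ and $A$ embeds equivariantly into $A(\HH)$ with finite index.
\end{enumerate}
\end{theorem}

\bp
Conditions (1) and (2) are equivalent by Proposition~\ref{prop:norm}, and (3) implies (1) by Proposition~\ref{prop:model}.

Assume (1), and take $(\NN,c)$ and $\HH=\Phi(\A)$ from Proposition~\ref{prop:inner}. The length of $\HH$ is at most $\sum_\gamma s(o,\gamma)\le|W|^2$. We have an equivariant embedding $\A\subset\A(\HH)$. It extends to $A$: by coamenability, the closure of $\A$ in $A(\HH)$ has a faithful invariant state, so it coincides with the closure in the GNS-representation.

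Let $r_0,r_1,\dots$ be the projections onto the simple summands of $\HH$, where $r_0$ corresponds to the copy of $F_0$ generated by $p$. They are invariant elements of $\A(\HH)$, and $r_0A(\HH)r_0=A(\NN,c)$. As $\HH=\A p$, each submodule $r_l\A r_0$ is nonzero. By (F), the ideal generated by $r_0$ contains a nonzero invariant element of $r_l\A(\HH)r_l$, that is, a multiple of $r_l$. So $r_0$ is full, which gives the Morita equivalence.

The space $\A(\HH)$ is spanned by the images of the $\A$-linear degree zero intertwiners $V\otimes\A\to\A(\HH)$, hence by the images of such maps $y\to\A(\HH)$ with $y\in I$. By (A), the latter correspond bijectively to the morphisms of Fock modules $\Phi(y)\to\HH$. Proposition~\ref{prop:bessel} gives
$$
\sum_{y\in I}\dim\Hom(\Phi(y),\HH)=\sum_{\gamma\in\Lambda/\Gamma}s(o,\gamma)\sum_{y\in I}s(y,\gamma)\le|W|^4.
$$
Each $y$ is a finitely generated $\A$-module, so $\A(\HH)$ is finitely generated as well.
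\ep

\begin{theorem}\label{thm:vN}
For an ergodic action of $G_q$ of subexponential growth,
$$
\pi_\phi(A)''\cong\bigoplus_{k=1}^m\B(H_k)\mathbin{\bar\otimes}N_k,\qquad m\le|W|^2,
$$
where each $N_k$ is a twisted group von Neumann algebra of a subgroup of $P$. If $A$ is infinite dimensional, then so are all the spaces $H_k$. In particular, there is no summand of type {\rm III} or~{\rm II}$_1$.
\end{theorem}

\bp
The decomposition is given by~\eqref{eq:corner} for the projections $p_k$ of Section~\ref{ssec:bessel}. Each of them contributes at least one to $\sum_{\gamma\in J}s(o,\gamma)$, so $m\le|W|^2$.

Suppose that some $H_k$ is finite dimensional. Then the operators $e_i^*$ on the corresponding Fock module are nilpotent. If $c_{ii}=0$, then~\eqref{eq:rel} gives $e_ie_i^*\ge1$. So all $c_{ii}$ are nonzero, which forces $\Gamma_k=0$. The Fock module is then finite dimensional, and $\A$ acts on it faithfully.
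\ep

\begin{remark}
The inclusion in Theorem~\ref{thm:main}(3) can be proper. For $G=SU(2)$ the module $V_{\omega_1}\otimes F_\gamma$ has length at most two, so the fusion graphs of the models have valency at most two. The quantum real projective plane, which has index two in a Podle\'s sphere, has the graph $D_\infty$~\cite{To,DY2}.
\end{remark}

\bigskip

\appendix
\section{Positivity of twisted Fock spaces}\label{app}

We prove Theorem~\ref{thm:positive}. We compute a determinant by the method of Jantzen~\cite{J1} and Kac--Kazhdan~\cite{KK}, follow the signature across one wall as in Vogan~\cite{Vo}, and finish by coherent continuation. A statement holds \emph{up to depth $R$} if it holds in all degrees whose height is within $R$ of the maximal one.

\subsection{Verma modules}\label{ssec:verma}
Let $\ff$ be the algebra with generators $f_i$ of degree $-\alpha_i$ and the quantum Serre relations. Let $k_i$ be the automorphism $f_j\mapsto q^{-(\alpha_i,\alpha_j)}f_j$. We use the following facts, see \cite[Chapter~1]{Lu} and \cite[Chapters~6 and~8]{J2}. The character of $\ff$ is $D^{-1}$. There are operators $\partial_i,\partial_i'$ with $\partial_if_j=\partial_i'f_j=\delta_{ij}$ and
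$$
\partial_i(um)=\partial_i(u)m+k_i(u)\partial_im,\qquad\partial_i'(um)=u\,\partial_i'm+\partial_i'(u)k_i(m).
$$
They are the transposes of left and right multiplication by $f_i$ for a nondegenerate symmetric bilinear form $(\cdot,\cdot)_0$ with $(1,1)_0=1$. Reversal of words preserves this form and exchanges $\partial_i$ with~$\partial_i'$.

For the moment let the numbers $c_i=c_{\tau i}$ be complex. For $i\notin S$ put $c_i=0$ and $\tau i=i$. Define $t_i=c_ik_ik_{\tau i}$ and $e_i=\partial_i-c_ik_i\partial'_{\tau i}$. Then
\begin{equation}\label{eq:e}
e_i(um)=k_i(u)e_im+\partial_i(u)m-k_i(\partial'_{\tau i}u)\,t_im.
\end{equation}
For $u=f_j$ this is~\eqref{eq:rel}, with left multiplication by $f_j$ in place of $e_j^*$. We call $\ff$, with these operators and the grading by $\bar P$, the Verma module.

Let $(f_{i_1}\cdots f_{i_n},m)_c$ be the constant term of $e_{i_n}\cdots e_{i_1}m$. The relations are invariant under the anti-involution exchanging $e_i$ and $f_i$. So this pairing of words is symmetric, and it descends to $\ff$ in both variables. For real $c$ the quotient by its radical is $L(c)$.

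The form $(\cdot,\cdot)_0$ is nondegenerate and is the limit of the forms coming from $V_\lambda$, so it is positive definite on real vectors. The same then holds for $(\cdot,\cdot)_c$ up to any given depth when $c$ is real and small. Identities that are polynomial in $c$ can be checked for such $c$. For instance, the $e_i$ satisfy the Serre relations, being the transposes of the $f_i$. We write $u\mapsto u^\dagger$ for the antihomomorphism with $f_i^\dagger=e_i$.

Put $x_i=c_iq^{(\bar\alpha_i,\bar\alpha_i)}$ for $i\in S$, and define $x^\beta$ for $\beta\in\bar Q_S$ multiplicatively.

\begin{lemma}\label{lem:casimir}
If a graded subquotient of the Verma module has a nonzero singular vector of degree $-\beta$, then $\beta\in\bar Q_S$ and $x^\beta q^{-(\beta,\beta)}=\pm1$.
\end{lemma}

\bp
Define
$$
\psi(f_{i_1}\cdots f_{i_n})=(-1)^nq^{-\sum_{k<l}(\alpha_{i_k},\alpha_{i_l})}f_{i_n}\cdots f_{i_1}.
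$$
Then $\partial_i\psi=-k_i\psi\partial_i'$ and $\partial_i'\psi=-k_i\psi\partial_i$. As for the quantum Casimir operator~\cite[Section~6.1]{Lu}, put $\Omega=\sum_b\psi(b)\check b^\dagger$, where $(b)$ and $(\check b)$ are homogeneous dual bases of $\ff$. We have
$$
\sum_bb\otimes\check bf_i=\sum_b\partial_i'b\otimes\check b,\qquad\sum_bb\otimes f_i\check b=\sum_b\partial_ib\otimes\check b.
$$
Expand $e_i\Omega$ by~\eqref{eq:e}. The first two terms cancel by the first identity. The third is $t_i\sum_b\psi(\partial_{\tau i}b)\check b^\dagger$, so the second identity gives $e_i\Omega=t_i\Omega e_{\tau i}$. The operator $\Omega$ is symmetric, hence $\Omega f_i=f_{\tau i}\Omega t_i$, first for small $c$ and then for all $c$.

By induction, $\Omega$ kills the words containing a letter outside $S$. It maps any other word $f_{i_1}\cdots f_{i_n}$, of degree $-\beta$, to $x^\beta q^{-(\beta,\beta)}f_{\tau i_1}\cdots f_{\tau i_n}$. On the other hand, $\Omega$ fixes singular vectors in subquotients. Considering $\Omega^2$ gives the result.
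\ep

\subsection{The determinant}
Define $B$ by $(u,m)_c=(Bu,m)_0$. Let $B_\eta$ be its restriction to the component of degree $-\eta\in\bar P$, and $\wp(\eta)$ the dimension of this component. Let $\nn\subset\g$ be the Lie algebra generated by the $F_i$, and $\nn_\beta$ its component of degree $-\beta$. For $\beta\in\bar Q_S$, the diagram automorphism $\tau$ acts on $\nn_\beta$.

\begin{lemma}\label{lem:det}
We have
$$
\det B_\eta=\prod_{\beta\in\bar Q_S}\prod_{n\ge1}\det\big(1-q^{-n(\beta,\beta)}x^\beta\tau\,\big|\,\nn_\beta\big)^{\wp(\eta-n\beta)}.
$$
\end{lemma}

\bp
The determinant is a polynomial in $x$ with constant term one. By Lemma~\ref{lem:casimir}, each irreducible component of its zero set is a component of a hypersurface $x^\beta q^{-(\beta,\beta)}=\pm1$ with $\beta\ne0$. The component determines $\beta$, and a sufficiently general point of it lies on no other such hypersurface.

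At such a point all composition factors of the radical have their generator in degree $-\beta$. They are Verma modules, because the equation of Lemma~\ref{lem:casimir} for the shifted parameter and $\beta'$ is the equation for $x$ and $\beta+\beta'$. Recall that a one-parameter deformation defines Jantzen's filtration by submodules $J^1\supset J^2\supset\cdots$, where $J^1$ is the radical and $\sum_k\dim J^k_{-\eta}$ is the order of vanishing of $\det B_\eta$. So the multiplicity of our component is $\wp(\eta-\beta)$ times a number independent of $\eta$. Therefore
\begin{equation}\label{eq:R}
\det B_\eta=\prod_\beta R_\beta\big((q^{-(\beta,\bar\alpha_i)}x_i)_i\big)^{\wp(\eta-\beta)},
\end{equation}
where $R_\beta$ is a polynomial with constant term one that divides a power of $1-x^{2\beta}$.

Transposing the definition of $e_i$ gives
\begin{equation}\label{eq:B}
B(1)=1,\qquad B(f_iu)=f_iB(u)-c_ik_i(B(u))f_{\tau i}.
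\end{equation}
The components of $\ff$ have constant dimension for $0<q\le1$, and $\ff=U\nn$ at $q=1$. So $\det B_\eta$ is continuous in $q\in(0,1]$ and has bounded degree. By induction on $\hgt\beta$, formula~\eqref{eq:R} shows that $R_\beta$ is continuous in $q\in(0,1)$ and has bounded degree. There are only finitely many possibilities for it, so it does not depend on $q$.

At $q=1$, formula~\eqref{eq:B} gives $B(yu)=yB(u)-B(u)\vartheta(y)$ for all $y\in\nn$, where $\vartheta$ is the endomorphism $F_i\mapsto c_iF_{\tau i}$ of $\nn$. Hence $B$ preserves the Poincar\'e--Birkhoff--Witt filtration and induces the symmetric powers of $1-\vartheta$. Its determinant is
$$
\prod_{\beta'}\prod_{n\ge1}\det(1-x^{\beta'}\tau\,|\,\nn_{\beta'})^{\wp(\eta-n\beta')}.
$$
Comparing this with the limit of~\eqref{eq:R}, again inductively, we find $R_\beta=\prod_{n\beta'=\beta}\det(1-x^{\beta'}\tau\,|\,\nn_{\beta'})$. Substitution into~\eqref{eq:R} proves the lemma.
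\ep

From now on we fix $\theta$, take $x_i=\eps_iq^{2(\nu,\bar\alpha_i)}$ with $\nu\in\mathfrak a$, and write $L(\nu)$ for $L(c)$. The fixed space of $\theta$ in $\nn_\beta$ has dimension one for $\beta\in\Delta^\theta_+$ and is zero otherwise. So, up to a positive analytic function of $\nu$,
\begin{equation}\label{eq:det}
\det B_\eta=\prod_{\beta\in\Delta_+^\theta}\prod_{n\ge1}\big((\nu,\beta^\vee)-n\big)^{\wp(\eta-n\beta)}.
\end{equation}
The filtration defined by the deformation $\nu+t\bar\rho$ therefore satisfies
\begin{equation}\label{eq:sum}
\sum_{k\ge1}\ch J^k=D^{-1}\sum_{\beta\in\Delta^\theta_+:\ (\nu,\beta^\vee)\in\N}z^{s_\beta\nu-\nu}.
\end{equation}

\subsection{Crossing one wall}
We write $\sch$ for the generating function of the signatures of the homogeneous components. A nondegenerate form is positive definite exactly when $\sch=\ch$.

\begin{lemma}\label{lem:wall}
For every sufficiently large $R$ there is $R'$ such that the following holds up to depth~$R$.
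\begin{enumerate}
\item[(1)] If $(\nu,\beta^\vee)>R'$ for all $\beta\in\Delta^\theta_+$, then the Verma module is positive definite.
\item[(2)] Let $\beta$ be a simple root of $\kk$, put $t=(\nu,\beta^\vee)$, and assume that $(\nu,\beta'^\vee)>R'$ for all other $\beta'\in\Delta_+^\theta$. If $t\in\N$, then $\sch L(\nu)=\ch L(\nu)=D^{-1}(1-z^{-t\beta})$. If $t\notin\N$, then $\ch L(\nu)=D^{-1}$. If $t<1$, then $L(\nu)$ is not positive definite.
\end{enumerate}
\end{lemma}

\bp
In (1) the form stays nondegenerate along the ray $\nu+t\bar\rho$, $t\ge0$, by~\eqref{eq:det}, and $c\to0$ along this ray. The last two claims in (2) also follow from~\eqref{eq:det}, since $\det B_\beta<0$ for $t<1$.

The assumption in (2) defines a convex $s_\beta$-invariant set, in which the form degenerates only for $t\in\N$. Let $\sigma_0$ be the signature character of the Verma module for $t<1$, and $\sigma_n$ that for $n<t<n+1$. Put $y=z^{-\beta}$. At $t=n$, formula~\eqref{eq:sum} shows that $J^1$ has a singular vector of degree $-n\beta$. The Verma module with parameter $s_\beta\nu$ is simple up to depth $R$. So, up to this depth, it is all of $J^1$, and $J^2=0$.

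The derivative of the form restricts on $J^1$ to a nonzero multiple of the standard form. The multiple is positive, because in degree $-n\beta$ the Verma module is positive definite for $t>n$. Hence, at $t=n$,
$$
\sigma_n=\sch L(\nu)+y^n\sigma_0,\qquad\sigma_{n-1}=\sch L(\nu)-y^n\sigma_0.
$$
Since $\sigma_n=D^{-1}$ for large $n$, summation gives $\sigma_0=D^{-1}(1-y)/(1+y)$. Therefore
$$
\sch L(\nu)=\sigma_0(1+2y+\dots+2y^{n-1}+y^n)=D^{-1}(1-y^n)=\ch L(\nu),
$$
as claimed.
\ep

\subsection{Proof of Theorem~\ref{thm:positive}}
Fix $\nu$. For $\gamma\in\bar P$ let $L_\gamma$ be $L(\nu+\bar\gamma)$ with degrees shifted by $\gamma$. All these spaces satisfy~\eqref{eq:rel} with the same $c$.

The module $V\otimes L_\gamma$ has a nondegenerate form and is generated by $V\otimes v$. Suppose that $L_\gamma$ is positive definite up to a sufficiently large depth, depending on $V$. Then $V\otimes L_\gamma$ is generated by an orthonormal family of singular vectors. These generate mutually orthogonal submodules, which must be nondegenerate. So $V\otimes L_\gamma$ is an orthogonal direct sum of modules $L_{\gamma+\mu}$, where the $\mu$ are weights of $V$.

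\smallskip\noindent
\emph{Step 1: a coherent family.} In Steps 1--3 we assume that $(\nu,\beta^\vee)\in\Z$ for all $\beta\in\Delta^\theta_+$. The group $W_\theta$ acts on $\bar P$ linearly by $w\gamma=\gamma+(w-1)\bar\gamma$, and affinely by $w\cdot\gamma=w\gamma+w\nu-\nu$. The root vectors of $\kk$ are homogeneous for the grading by $\bar P$, so the image of $R(G)$ in $\Z[\bar P]$ is invariant under the linear action.

Let $X$ be the set of $\gamma$ for which $\nu+\bar\gamma$ is dominant and regular, and put
$$
C_\gamma=D^{-1}\sum_{w\in W_\theta}(-1)^wz^{w\cdot\gamma}.
$$
Call a family $(a_\gamma)_{\gamma\in\bar P}$ of formal series \emph{coherent at $\gamma$} if
\begin{equation}\label{eq:coh}
\ch V\cdot a_\gamma=\sum_\mu\dim V(\mu)\,a_{\gamma+\mu}
\end{equation}
for all fundamental modules $V$. The family $(C_\gamma)_\gamma$ is coherent everywhere.

For $\gamma\in X$ put $a_\gamma=\sch L_\gamma-C_\gamma$. Extend this by $a_{w\cdot\gamma}=(-1)^wa_\gamma$, and by zero on the walls $(\nu+\bar\gamma,\beta)=0$. We say that $\gamma$ is \emph{remote} if it is sufficiently far from all intersections of two distinct walls.

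Let $\gamma\in X$ be remote and $V$ fundamental. By Lemma~\ref{lem:wall}, $V\otimes L_\gamma$ is an orthogonal sum of modules $L_{\gamma'}$ with $\gamma'\in X$, and up to a large depth the characters of $L_\gamma$ and $L_{\gamma'}$ are $C_\gamma$ and $C_{\gamma'}$. So the multiplicities are the coefficients in $\ch V\cdot C_\gamma=\sum_{\gamma'\in X}n_{\gamma'}C_{\gamma'}$. It follows that $(a_\gamma)_\gamma$ is coherent at $\gamma$. By antisymmetry it is coherent at all remote points.

\smallskip\noindent
\emph{Step 2: the family vanishes at remote points.} The $R(G)$-module $\Z[\bar P]$ is presented by the generators $z^\gamma$ and the relations~\eqref{eq:coh}. It is finitely generated, and $R(G)$ is noetherian. So the $z^\gamma$ in some ball generate it, and all relations among them follow from the relations~\eqref{eq:coh} in a larger ball. By translation the same radii work for every center.

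Hence near each remote point our family agrees with a unique family that is coherent everywhere. After enlarging the balls, neighboring points give the same family. The intersections of walls are affine subspaces of codimension two through $-\nu$. So any two sufficiently remote points can be joined through remote points, by first moving away from $-\nu$. Thus a single everywhere coherent family agrees with $(a_\gamma)_\gamma$ at all sufficiently remote points.

Choose a regular $\mu_0\in P_+$ such that no element of $W\mu_0$ is orthogonal to a root of $\kk$. For remote $\gamma$ and $\mu=n\mu_0$ with $n$ large, we get
$$
m_\mu a_\gamma=\sum_{w\in W}a_{\gamma+w\mu}.
$$
If $a_\gamma\ne0$, the left side has a term of height $\hgt\mu+O(1)$. Each summand on the right is $\pm a_{\gamma'}$, where $\gamma'=w'\cdot\gamma+w'w\mu\in X$ for some $w'\in W_\theta$. Since $w'w\mu$ is the image of a weight of $V_\mu$, we have $\hgt\gamma'\le\hgt\mu+O(1)$. The distance from $\gamma'$ to the walls tends to infinity with $n$. So, by Lemma~\ref{lem:wall}(1), all terms of $a_{\gamma'}$ lie below $\hgt\gamma'$ by an amount tending to infinity. This contradiction shows that $a_\gamma=0$.

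The same argument works with $\ch$ in place of $\sch$. Thus $L_\gamma$ is positive definite with character $C_\gamma$ for remote $\gamma\in X$.

\smallskip\noindent
\emph{Step 3: the remaining integral parameters.} By~\eqref{eq:sum} and induction, the composition factors of the Verma module at $\gamma$ have their generators in degrees from $W_\theta\cdot\gamma$. Hence $D\ch L_\gamma$ is supported on this orbit, for every $\gamma$.

Take $\gamma\in X$ and $\lambda=n\rho$ with $\gamma+\lambda$ remote. The lowest weight of $V_\lambda$ is $-\lambda$, so $V_\lambda\otimes L_{\gamma+\lambda}$ is a sum of positive definite modules $L_{\gamma'}$ with $\hgt\gamma'\ge\hgt\gamma$. Its character is $\chi_\lambda C_{\gamma+\lambda}=\sum_{\gamma'\in X}n_{\gamma'}C_{\gamma'}$. Here $n_\gamma$ is the alternating sum over $w\in W_\theta$ of the coefficients of $z^{w\cdot\gamma-\gamma-\lambda}$ in $\chi_\lambda$. Since $\hgt(w\cdot\gamma)<\hgt\gamma$ for $w\ne1$, we get $n_\gamma=1$, and no $L_{w\cdot\gamma}$ with $w\ne1$ occurs. Comparing the parts supported on $W_\theta\cdot\gamma$ shows that $L_\gamma$ occurs and has character $C_\gamma$. This proves sufficiency and the character formula.

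By comparing leading terms of characters, for $\gamma\in X$ and any $V$ the module $V\otimes L_\gamma$ is now a sum of modules $L_{\gamma'}$ with $\gamma'\in X$. Suppose that $L_0$ is positive definite, and take $\lambda=n\rho\in X$. The vector $\xi_\lambda\otimes v$ gives an embedding $L_\lambda\to V_\lambda\otimes L_0$. As $V_\lambda$ is self-dual, we get a nonzero morphism $V_\lambda\otimes L_\lambda\to L_0$. Hence $0\in X$.

\smallskip\noindent
\emph{Step 4: integrality.} Suppose that $L_0$ is positive definite and $(\nu,\beta^\vee)\notin\Z$ for a simple root $\beta$ of $\kk$. Then $(\nu+\bar\gamma,\beta^\vee)\notin\Z$ for all $\gamma\in\bar P$. Consider the points $\gamma$ at which $(\nu+\bar\gamma,\beta'^\vee)$ is large for all positive roots $\beta'\ne\beta$. By Lemma~\ref{lem:wall}(2), the modules at and near such a point have Verma characters up to a large depth. If $L_\gamma$ is positive definite, comparison of characters shows that $V\otimes L_\gamma$ contains $L_{\gamma+\mu}$ for every weight $\mu$ of a fundamental module $V$. So positivity passes from $\gamma$ to its neighbors.

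The module $L_{n\rho}\subset V_{n\rho}\otimes L_0$ is positive definite. For large $n$ we can move from $n\rho$ to $ns_\beta\rho$ through points of the above kind, staying near the segment between them. So $L_{ns_\beta\rho}$ is positive definite, which contradicts the last claim of Lemma~\ref{lem:wall}(2). \qed

\bigskip

\end{document}
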